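# The Brauer–Manin obstruction to zero-cycles of degree one on rationally connected varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the finiteness of Tate–Shafarevich groups, we prove that the Brauer–Manin obstruction is the only obstruction to the existence of a zero-cycle of degree one on every smooth projective rationally connected variety over a number field. Under the same assumption, it is the only obstruction to the existence of a rational point on every del Pezzo surface of degree four.

## 1. Introduction

Call a variety *nice* if it is smooth, projective and geometrically connected. Conjecture (E) of Colliot-Thélène–Sansuc [CS1] and Kato–Saito [KS] predicts the following for a nice variety $X$ over a number field.

> **(E₁)** If $X$ has a family of local zero-cycles of degree $1$ orthogonal to $\operatorname{Br}X$, then $X$ has a zero-cycle of degree $1$.

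Creutz and Viray [CV, §3] use Conjecture (E) to motivate their question on degrees. Even for curves, (E₁) is known in general only under the following hypothesis [Sa].

> **(Ш)** The Tate–Shafarevich groups of Jacobians over number fields are finite.

**Theorem 1.** *Assume* (Ш). *Then* (E₁) *holds for every nice rationally connected variety over every number field.*

**Corollary 2.** *Assume* (Ш), *and work over any number field.*

1. *A nice polarized rationally connected variety $X$ of degree $d$ has a zero-cycle of degree $1$ if and only if it has a family of local ones orthogonal to $(\operatorname{Br}X)[d^\infty]$.*
2. *A del Pezzo surface of degree $4$ with nonempty Brauer–Manin set has a rational point.*
3. *A smooth cubic surface with nonempty Brauer–Manin set has a closed point of degree $1$, $4$ or $10$.*
4. *Smooth Fano complete intersections of dimension at least $3$ satisfy the Hasse principle for zero-cycles of degree $1$.*

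These follow from Theorem 1 by, respectively, [CV, Proposition 3.2], the Amer–Brumer theorem [Br], Coray's theorem [Co], and the triviality of $\operatorname{Br}X/\operatorname{Br}k$.

**Previous results.** Over number fields, (E₁) was known for rationally connected varieties with extra structure.

- Unconditionally, it holds for conic bundles over $\mathbb P^1$ (Salberger [Sal]). It also holds for homogeneous spaces, and for fibrations over $\mathbb P^n$ whose fibres satisfy (E) (Harpaz–Wittenberg [HW]).
- Under (Ш), Hasse principles are known for certain diagonal cubics (Swinnerton-Dyer [SD]) and for certain intersections of two quadrics (Morgan–Skorobogatov [MS], after Wittenberg [Wi], who also assumed Schinzel's hypothesis). See [CSk] for recent work using known cases of the Birch–Swinnerton-Dyer conjecture.

To our knowledge, (E₁) for all cubic surfaces, or all quartic del Pezzo surfaces, was open even under (Ш) and Schinzel's hypothesis together. Over global function fields, Tian [Ti] proved (E) for rational surfaces; see [TX] and [SS] for later work.

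Theorem 1 is conditional, and we do not prove the approximation part of (E). Hypothesis (Ш) is used only in Lemma 10.

**Method.** Fix a prime $\ell$. We descend the existence of a point of degree prime to $\ell$ along a tower of Kummer extensions. At each step we construct two curves $C,\Gamma$ with $\mu_\ell$-actions, and an invariant family of zero-cycles on $X$ parametrized by $C\times\Gamma$. We then find a twist for which both curves have a divisor of degree $1$.

The twisting argument builds on [SD], Mazur–Rubin [MR] and Harpaz–Skorobogatov [HS]. Twisting was applied to zero-cycles on quotients of products of hyperelliptic curves in [CSS]. The idea of controlling the Albanese variety of a space of curves appears in Voisin [Vo] and in Tian's work with Kollár (see [Ti]).

## 2. Three lemmas

Throughout, $G=\mu_\ell$. For a $G$-variety $V$ over $K$ and $\tau\in K^\times/K^{\times\ell}$, we write $V^\tau$ for the twist.

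A variety is *$\ell$-soluble* if it has a closed point of degree prime to $\ell$. For a smooth geometrically integral variety over a number field, such a point can be moved into any dense open set, with residue field linearly disjoint from any given finite extension. This follows from Riemann–Roch on a curve and Hilbert irreducibility.

We use Moret-Bailly's theorem [MB, Théorème 1.3] in the following form. Let $\mathcal W$ be smooth, quasi-projective and surjective over a ring of $T$-integers, with geometrically integral generic fibre. For each $v$ in a proper subset of $T$, fix a finite Galois extension $L_v/k_v$ and a nonempty Galois-stable open subset of $\mathcal W(L_v)$. Then $\mathcal W$ has a $T$-integral algebraic point all of whose conjugates lie in these open sets.

### Homology classes

Let $f:V\to S$ be smooth and separated of relative dimension $e$, with $\ell$ invertible on $S$. Let $h_n(V)$ be the truncation of $Rf_!\mathbb Z/\ell^n(e)[2e]$ to degrees $\ge-1$. Its stalks in degrees $0$ and $-1$ are $H_0$ and $H_1$ of the geometric fibres. It is covariant in $V$ and commutes with base change. A section $x$ has a class $[x]\in H^0(S,h_n(V))$. For a sheaf $\mathcal F$ of $\mathbb Z/\ell^n$-modules on $S$,
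$$\operatorname{Hom}(h_n(V),\mathcal F[1])=H^1(V,f^*\mathcal F).$$

Now let $V$ be geometrically connected over a field $F$. Write $h(V)$ for the $\ell$-adic analogue, and put $\Lambda_V=H_1(V_{\bar F},\mathbb Z_\ell)$. A *virtual point* is a class $\alpha\in H^0(F,h(V))$ of degree $1$. It splits $h(V)$. It therefore corresponds to a $\Lambda_V$-torsor $t_\alpha$ on $V$ that is geometrically the maximal abelian pro-$\ell$ cover. For a zero-cycle $z$,
$$t_\alpha(z)=[z]-(\deg z)\alpha\in H^1(F,\Lambda_V).$$

Virtual points push forward along morphisms and, by purity, along rational maps to nice varieties. If $V$ is nice, $t_\alpha$ respects rational equivalence. On cycles of degree zero, and with coefficients $\Lambda_V/\mathrm{tors}$, it is the Kummer class of the Albanese image.

**Lemma 3.** *Let $U$ be smooth and connected over an algebraically closed field of characteristic $\ne\ell$, with $H^1(U,\mathbb Z/\ell)=H^2(U,\mathbb Z/\ell)=0$. Let $f_j:P_j\to U$ be finitely many smooth morphisms with geometrically irreducible generic fibres, surjective outside codimension $2$. Their fibre product $\Pi$ is connected, and $H_1(\Pi,\mathbb Z/\ell^n)=\bigoplus_j H_1(P_j,\mathbb Z/\ell^n)$.*

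*Proof.* By purity we may assume the $f_j$ surjective. Let $f:\Pi\to U$ be the projection. The direct image of $\mathbb Z/\ell^n$ under $f$ or $f_j$ is $\mathbb Z/\ell^n$. By the Leray sequence, it suffices to prove $R^1f_*=\bigoplus R^1f_{j*}$.

Over a strict localization of $U$, every $f_j$ has a section. A class in $H^1$ that vanishes on the geometric generic fibre then vanishes on the generic fibre, because it vanishes on a section. By normality it is zero. So every class on $\Pi$ is the sum of its restrictions to the factors, since this holds on the geometric generic fibre. ∎

### Moving integral points

**Lemma 4.** *Let $O$ be the ring of $T$-integers of a number field $k$, with $\ell\in O^\times$. Let $\mathcal V$ be smooth and quasi-projective over $O$, let $b\in\mathcal V(O)$, and let $Z\subset\mathcal V$ be closed. Suppose that either*

(i) *$Z$ has codimension at least $2$ and does not contain $b$; or*

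(ii) *$Z=\{s=0\}\supset b$, with $ds$ nowhere zero along $b$.*

*Then $\mathcal V\setminus Z$ has a $T$-integral point over an extension of $k$ of prime degree $>\ell$. In case* (ii), *the value of $s$ can avoid any given finite set.*

*Proof.* Since $\operatorname{Pic}O$ is finite, we may replace $\mathcal V$ by an affine neighbourhood of $b$. Let $I$ be the ideal of $b$. After multiplying $\mathcal V$ by a vector bundle over $O$, the module $I/I^2$ has a basis $s,f_1,\dots,f_{m-1}$, with $s$ the given function in case (ii).

In case (i), prime avoidance lets us alter the $f_i$ by elements of $I^2$ so that their common zero locus meets $Z$ in a finite set. In both cases, shrinking this locus gives a smooth connected relative curve $\mathcal S\supset b$ with $\mathcal S\cap Z\subset b$.

Take a normal projective compactification of $\mathcal S$, and let $\mathcal J$ be the ideal of its boundary. Since $b$ is affine, the maps $H^1(\mathcal J((n-1)b))\to H^1(\mathcal J(nb))$ are surjective. The modules are noetherian, so these maps are eventually bijective. Thus for large $n$ there is $\varphi\in H^0(\mathcal J(nb))$ with leading term $s^{-n}$ along $b$.

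The section $1-\ell^j\varphi$ of $\mathcal O(nb)$ has no zero on $b$ or on the boundary. Its zeros therefore give integral points of $\mathcal S\setminus b$. Take $n$ a large prime, and $j$ large and prime to $n$. At a place $v\mid\ell$ the $n$ zeros are close to $b$ and satisfy $v(s)=jv(\ell)/n$. They form one closed point of degree $n$, and $v(s)$ is as large as we wish. ∎

### Spaces of zero-cycles with trivial first homology

**Lemma 5.** *Let $F$ be finitely generated over $\mathbb Q$, and let $M$ be a nice $G$-variety over $F$ of dimension $\ge2$. Let $\Phi\to M^G$ be a morphism from a nice variety with a virtual point $\alpha$. Suppose that, over a finitely generated regular extension $F_2/F$, there is an effective zero-cycle $z_2$ on $\Phi$ of degree prime to $\ell$ with $t_\alpha(z_2)=0$. Let $t$ be the torsor on $M$ given by the image of $\alpha$.*

*There is an integer $n$ with the following property. Suppose that, over a finitely generated extension $F_1/F$, there is a zero-cycle $z_1$ on $M$ of degree prime to $\ell$ with $t(z_1)=0$ in $H^1(F_1,\Lambda_M/\ell^n)$. Then there is a nice $G$-variety $N$ over $F$ such that:*

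(a) *$H_1(N_{\bar F},\mathbb Z/\ell)=0$;*

(b) *$N(F_1)$ and $N^G(F_2)$ are nonempty;*

(c) *there is an equivariant rational map $N\dashrightarrow\operatorname{Sym}^eM$, with $\ell\nmid e$, whose general value avoids any given proper closed subset of $M$.*

*Proof.* Put $A=\operatorname{Alb}M$, $\Lambda=\Lambda_M$ and $\bar\Lambda=T_\ell A$. Over a finitely generated field, $\bar\Lambda$ has no invariants, and the Kummer map $\kappa$ of $A$ has finite kernel of order prime to $\ell$. The two pullbacks of $a_0=\operatorname{alb}(z_2)$ to $\operatorname{Frac}(F_2\otimes_FF_2)$ differ by an element of $\ker\kappa$. Hence $a_0$ is defined over $F$. It is fixed by $G$.

*Correcting $z_1$.* Let $\ell^m$ kill $\Lambda_{\rm tors}$, and let $\iota:\bar\Lambda\to\Lambda$ be multiplication by $\ell^m$. Using an ample curve in $M$, choose $c=\ell^uc'$ with $\ell\nmid c'$ such that, over every extension of $F$, each point $cb$ with $b\in A$ is the Albanese image of a cycle $z(b)$ of degree zero. Then $t(\ell^mz(b))=c\,\iota\kappa(b)$. Take $n=m+u$.

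By hypothesis $t(z_1)=\ell^u\iota\beta$ for some $\beta\in H^1(F_1,\bar\Lambda)$. Multiply $z_1$ by $\deg z_2$, so that it has the degree of a multiple of $a_0$. Then $\ell^n\beta$ is a Kummer class. So is $\beta$, since the $\ell^n$-torsion of $H^1(F_1,\bar\Lambda)$ comes from torsion points. Write $\beta=\kappa(b)$.

The cycle $c'z_1-\ell^mz(b)$ is killed by $t$. Replacing $z_1$ by a prime-to-$\ell$ multiple of it, we may assume that $t(z_1)=0$ and that $\operatorname{alb}(z_1)$ is a multiple of $a_0$.

*Construction.* Let $U$ be the open subset of a product of projective spaces parametrizing smooth complete intersection curves $E\subset M$ of large degree, for a $G$-linearized polarization. Choose $e$ large, prime to $\ell$, and divisible by $\deg z_1$ and $\deg z_2$. Let $Z$ parametrize pairs $(E,D)$, where $D\in\operatorname{Sym}^eE$ has Albanese image $(e/\deg z_2)a_0$.

The torsors $t(D)$ form a $\Lambda$-torsor on $Z$. Its pushout to $\bar\Lambda$ is constant. That constant torsor is trivial over $F_2$, hence over $F$, and its trivialization is unique over every finitely generated extension. The preimage of this trivialization is a $\Lambda_{\rm tors}$-torsor $N^\circ\to Z$. Every pair $(E,D)$ over a finitely generated field with $t(D)=0$ lifts to $N^\circ$.

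Pushing $\alpha$ forward over the stack $BG$ gives a $G$-action on $t$ that fixes the image of $t_\alpha$. So $G$ acts on $N^\circ$. Let $N$ be an equivariant smooth compactification. Property (c) holds because the linear systems $|D|$ are base point free.

A curve through $z_1$ and Riemann–Roch give an $F_1$-point. Now take $D$ to be a multiple of $z_2$, with a trivialization coming from $\Phi$, and let $E$ vary through its support. This gives an equivariant rational map to $N_{F_2}$ from a product of projective spaces, which has a rational fixed point. A rational fixed point passes along such a map: blow it up and use induction on the dimension, as in the argument of Kollár and Szabó. This proves (b).

*First homology.* Geometrically, the fibre $Z_E$ is a projective bundle over $\ker(\operatorname{Jac}E\to A)$. By the Lefschetz theorem, $N_E^\circ$ is connected and
$$H_1(N_E^\circ,\mathbb Z_\ell)=\ker\big(H_1(E,\mathbb Z_\ell)\to\Lambda\big).$$
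This group is generated by conjugate vanishing cycles. Two of them have intersection number $1$, because the system contains a cuspidal curve. Its monodromy coinvariants therefore vanish.

Thus $H_1(N,\mathbb Z_\ell)$ is generated by lifts of meridians of the discriminant. Over a general nodal curve, $Z$ and $N^\circ$ extend smoothly, using divisors in the smooth locus. So these meridians have contractible lifts, proving (a). ∎

## 3. Reduction to a Kummer extension

It suffices to show that the variety $X$ of Theorem 1 is $\ell$-soluble for each $\ell$. We may assume $\dim X>0$. Let $(z_v)$ be the given local cycles.

### A 2-connected open subset

The group $\operatorname{Br}\bar X$ is finite. Over a finite extension $k'/k$, choose Severi–Brauer schemes over $X_{k'}$ whose classes generate it. Enlarge $k'$ so that they split at all points above the supports of the $z_v$. This is automatic for almost all $v$.

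Let $X_1\to X$ be the Weil restriction of their fibre product along $X_{k'}\to X$. Then $X_1$ is rationally connected, $\operatorname{Br}\bar X_1=0$, and the $z_v$ lift. The map $\operatorname{Br}X\to\operatorname{Br}X_1$ is surjective, since the fibres are forms of products of projective spaces. So we may assume $\operatorname{Br}\bar X=0$.

Next we use Liang's argument [Li]. Fix a large finite set $T$ of places. Add to $(z_v)$ a large multiple, divisible by $\ell$, of a global closed point. For $v\in T$, the cycles become rationally equivalent to reduced effective ones.

Choose $K/k$ realizing their étale algebras at $T$ and linearly disjoint from the splitting field of $\operatorname{Pic}\bar X$. Its degree is prime to $\ell$, and $\operatorname{Br}X$ surjects onto $\operatorname{Br}X_K/\operatorname{Br}K$. Hence $X(\mathbb A_K)^{\operatorname{Br}}\ne\emptyset$.

By descent theory [CS2], some universal torsor over $X_K$ has points everywhere locally. Over $\mathbb C$ this torsor is 2-connected, because $X$ is simply connected and $H_2(X,\mathbb Z)$ is torsion-free and dual to $\operatorname{Pic}\bar X$. Take its Weil restriction to $\mathbb Q$ and compactify. We are reduced to the following situation, which we keep from now on:

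> $X$ is nice and rationally connected over $\mathbb Q$, has points everywhere locally, and contains a dense open $X^\circ$ that is 2-connected over $\mathbb C$.

### A family of rational curves

**Lemma 6.** *There is a finite set $T_0\ni\ell,\infty$ of places of $\mathbb Q$ and, over $\mathbb Z[1/T_0]$, smooth models of $X^\circ\subset X$ with $X$ projective, a smooth scheme $\Omega$ with geometrically integral fibres, a map $z:\Omega\to X$, and a smooth map $P\to\Omega\times X^\circ$, such that:*

1. *$P$ carries a family of maps $u:\mathbb P^1\to X$. Above $(\omega,x)$ we have $u(0)=x$, the map $u$ is constant with value $z(\omega)$ on the divisor $\ell[\infty]$, and $H^1(u^*T_X(-[0]-\ell[\infty]))=0$.*
2. *For each geometric point $\omega$, the map $P_\omega\to X^\circ_\omega$ satisfies the hypotheses of Lemma 3. The groups $H_1(P_\omega,\mathbb Z_\ell)$ form a lisse sheaf $\Lambda$, and some $t\in H^1(P,\Lambda)$ is the universal class on each $P_\omega$.*
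3. *There is a fibrewise dense open $U_1\subset\Omega\times X^\circ$ and a smooth surjection $P'\to U_1$ with geometrically integral fibres. There are maps $p_1,\dots,p_d:P'\to P$ over $\Omega\times X^\circ$, with $\ell\nmid d$, such that $\sum p_i^*t=0$.*
4. *Let $U\subset X^\circ$ be the image of $U_1$. For each $x\in U(\bar{\mathbb F}_p)$, some $\omega\in\Omega(\mathbb F_p)$ has $(\omega,x)\in U_1$. Every fibre of $P'$ over a finite field has a rational point.*

*Proof.* It suffices to arrange (1)–(3) over $\mathbb Q$. We then spread out, and Lang–Weil gives (4).

Work over $\mathbb Q(X)$, with $z$ the generic point. By Kollár [Ko], there is a geometrically irreducible family of very free curves with $u(\infty)=z$ for which evaluation at $0$ has geometrically irreducible generic fibre.

This evaluation may miss finitely many divisors. Choose a Galois-stable finite set of very free curves through $z$ that meet these divisors away from $z$. Attach them, and the variable curve $u$, to a line contracted to $z$ and carrying the marked point $\infty$. Put the second marked point on any noncontracted component.

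These trees are unobstructed with both marked images fixed, and they lie in one irreducible component of the space of stable maps. On the unobstructed part of this component, evaluation is smooth and meets every divisor. Its generic fibre is connected and contains a geometrically irreducible subvariety, so it is geometrically irreducible.

Restrict to irreducible curves, parametrize them, and precompose with the $\ell$-th power map. Restrict to $X^\circ$. This gives $P$ and (1). Replacing the base $\Omega$ by $P$ supplies a section, which normalizes $t$. This gives (2).

Since $X^\circ$ is simply connected, the generic fibre of $P\to\Omega\times X^\circ$ contains an affine curve $E$ whose geometric $H_1$ surjects onto that of $P_\omega$. Let $A$ be the semiabelian Albanese variety of $P_\omega$, with origin at the section. For large $d$, the zero fibre of $\operatorname{Sym}^dE\to A$ is an affine space bundle over a torsor under the connected kernel of the map from the generalized Jacobian of $E$ to $A$.

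On this fibre the sum of the classes $t$ vanishes modulo $\Lambda_{\rm tors}$. It is therefore killed by a $\Lambda_{\rm tors}$-cover, which is geometrically connected by the surjectivity on $H_1$. Finally, order the $d$ points. The result is still geometrically connected, since each affine linear system has monodromy $S_d$. This is $P'$. ∎

### The tower

Call a number field $k$ *suitable* if $\ell=2$ or $[k(\mu_\ell):k]=2$.

**Proposition 7.** *Assume* (Ш). *Let $k$ be suitable, and let $a\in k^\times\setminus k^{\times\ell}$ be an $\ell$-th power at all places above $T_0$. If $X$ is $\ell$-soluble over $k(a^{1/\ell})$, then it is $\ell$-soluble over $k$.*

*Proof of Theorem 1 from Proposition 7.* Choose a nice curve in $X$ with local points at $T_0$. By Moret-Bailly's theorem it has a reduced very ample divisor totally split at $T_0$. Hilbert irreducibility gives a nearby closed point, still totally split at $T_0$, with Galois group $S_m$. Its splitting field is unramified at $\ell$, so adjoining $\mu_\ell$ gives the group $S_m\times\mathbb F_\ell^\times$.

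A Sylow $\ell$-subgroup of $S_m$ acts on each of its orbits $\mathbb F_\ell^e$ by the maps $x_i\mapsto x_i+f_i(x_1,\dots,x_{i-1})$. Adjoin the element that acts by $-1$ on every orbit and by inversion on $\mu_\ell$. The resulting subgroup has a suitable fixed field $k_0$, of degree prime to $\ell$.

Choose one orbit. The stabilizers of the subsets $\{x_1=\dots=x_j=0\}$ define a tower $k_0\subset\dots\subset k_e$ of suitable fields, with $X(k_e)\ne\emptyset$. At each step, Galois acts on the next coordinate by affine maps whose linear part is the cyclotomic character. So each step is a $\mu_\ell$-torsor, and it is trivial above $T_0$. Apply Proposition 7 down the tower. ∎

The rest of the paper proves Proposition 7. We may replace $k$ by any suitable extension of degree prime to $\ell$. If $\ell=2$, we arrange that $k$ has a complex place.

## 4. Cyclic covers of the line mapping to $X$

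Let $\mathcal H$ be the affine space of polynomials $g(\xi)$ of degree at most $r$, where $\ell\mid r$. Let $C$ be the family of projective curves $y^\ell=g(\xi)$.

**Proposition 8.** *After a suitable extension of $k$ of degree prime to $\ell$, there is a multiple $r\ge10\ell$ of $2\ell$ and a nice $G$-variety $N$ over $k(\mathcal H)$ such that:*

(a) *geometrically, $H_1(N,\mathbb Z/\ell)=0$;*

(b) *$N^G$ has a point over $k^\sharp(\mathcal H)$, for a finitely generated regular extension $k^\sharp/k$;*

(c) *there is an equivariant rational map $N\dashrightarrow\operatorname{Sym}^e\operatorname{Mor}(C,X)$ with $\ell\nmid e$;*

(d) *there is a smooth integral $k$-variety $\mathcal T$ dominating $\mathcal H$, with $N(k(\mathcal T))\ne\emptyset$, and a closed point of $\mathcal T$ of degree prime to $\ell$ at which $C$ is smooth and everywhere locally $\ell$-soluble.*

*Proof.* **Step 1: an integral point.** Put $k'=k(a^{1/\ell})$. The variety $\operatorname{Res}_{k'/k}X$ is $\ell$-soluble, so after extending $k$ there is $x\in U(k')$.

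Consider the Weil restriction of $X$ between the rings of $T_0$-integers. The locus where no conjugate lies in $U$ has codimension at least $2$. By Lemma 4(i), we may assume that above every prime $v$ outside $T_0$ there is a prime of $k'$ at which $x$ reduces into $U$. If $a\notin k_v^{\times\ell}$, there is only one prime above $v$.

Let $T$ consist of the places above $T_0$, those where $a$ is not a unit, and those above which $x$ is not integral on $U$. Put $O=O_{k,T}$ and $O'=O[a^{1/\ell}]$.

Let $\mathcal W$ parametrize a point $\omega\in\Omega$ together with a point of $P'$ above $(\omega,x)$, defined after tensoring with $O'$. It is smooth over $O$, with nonempty geometrically integral fibres. By Lemma 6(4), it has a $k_v$-point for every $v\in T$ with $a\notin k_v^{\times\ell}$.

Moret-Bailly's theorem gives an integral point of $\mathcal W$ over a field totally split at those $v$. A second application gives one over a field unramified at the primes outside $T$ where the first field ramifies. Let $\Theta$ be the disjoint union of ten copies of the spectra of the two rings of $T$-integers. Inverting finitely many primes below primes of degree one, we may assume $\operatorname{Pic}\Theta=0$. We now have a point of $\mathcal W(\Theta)$, and:

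- for every $v\in T$, either $a\in k_v^{\times\ell}$ or $\Theta(k_v)\ne\emptyset$;
- above every prime of $O$, the scheme $\Theta$ has an unramified point.

Put $r=\ell\deg\Theta$.

**Step 2: combs.** Choose a function $\theta$ on $\Theta$ whose characteristic polynomial $p(\xi)$ is separable and has a simple root modulo every prime of $O$. Locally this is possible: take a nonzero generator of the residue field at an unramified point, and $0$ elsewhere. Having no simple root is a condition of codimension at least $2$. So $\theta$ exists by strong approximation on affine space outside codimension $2$ [CX].

Blow up closed points of $\mathbb P^1_O$ to resolve the curve $p=0$. We obtain a regular surface $\mathcal D$ containing $\Theta$. Since $H^1(\mathcal D,\mathcal O)=0$ and $\operatorname{Pic}\Theta=0$, there is a rational function $\psi\in H^0(\mathcal O(\Theta))$ that generates $\mathcal O(\Theta)$ along $\Theta$. Subtracting a constant, assume $\psi(\infty)=0$.

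Let $\tilde{\mathcal D}$ be the blowup of $\mathcal D\times\mathbb A^1_s$ along $\Theta\times0$, and let $\tilde\Theta$ be the strict transform of $\Theta\times\mathbb A^1$. This is a flat family of curves over $\mathbb A^1_O$. Its fibre $\mathcal D_0$ is a comb: the handle $\mathcal D$ with $\mathbb P^1_\Theta$ attached along $0$. The divisor $\tilde\Theta$ meets the teeth at $\infty$.

Let $\mathcal B\to\mathbb A^1_O$ be the vector bundle of sections of $\mathcal O(\ell\tilde\Theta)$. Let $\mathcal C\to\mathcal B$ be the corresponding family of $G$-covers. On the generic fibre, over $s\ne0$, multiplication by $p^\ell$ identifies $\mathcal B$ with $\mathbb G_m\times\mathcal H$ and $\mathcal C$ with $C$. Define:

- $\mathcal R\to\mathbb A^1_O$, the scheme of maps $u:\mathcal D_s\to X$ with $H^1(u^*T_X(-\ell\tilde\Theta))=0$;
- $\mathcal M\to\mathcal B$, the scheme of maps $f$ from fibres of $\mathcal C$ to $X$ with $H^1(f^*T_X)=0$.

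Both morphisms are smooth. Composition gives a map $\mathcal R\times_{\mathbb A^1}\mathcal B\to\mathcal M^G$.

The point of $\mathcal W(\Theta)$ includes a map $\omega:\Theta\to\Omega$. Let $\Pi$ parametrize a point $x'\in X^\circ$ and a $\Theta$-point of $P$ above $(\omega,x')$. Contracting the handle to $x'$ defines $\Pi\to\mathcal R_0$, by Lemma 6(1).

Put $\Pi_a=\operatorname{Res}_{O'/O}\Pi$. The cover defined by $s=0$ and the constant function $a$ has algebra
$$\bigoplus_{i=0}^{\ell-1}a^{i/\ell}\,\mathcal O(-i\tilde\Theta)\subset\mathcal O_{\mathcal D_0}\otimes O'.$$
A point of $\Pi_a$ gives a map $\mathcal D_0\otimes O'\to X$ that equals $z\circ\omega$ on $\ell\tilde\Theta$. It therefore descends to this cover. The required $H^1$ vanishes, because the algebra contains $\mathcal O(-\ell\tilde\Theta)\otimes O'$ with quotient finite over the base.

We obtain $\Pi_a\to\mathcal M$, compatibly with the diagonal $\Pi\to\Pi_a$. Replace $\mathcal R$ and $\mathcal M$ by their connected components containing these images.

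**Step 3: homology classes.** Let $\pi:\Theta\to\operatorname{Spec}O$ be the structure map. The degree and the class $t$ define a morphism
$$h_n(\Pi)\longrightarrow\mathbb Z/\ell^n\oplus(\pi_*\omega^*\Lambda/\ell^n)[1].$$
It is an isomorphism by Lemma 3. Indeed, each geometric fibre of $\Pi$ is an iterated affine space bundle over a fibre product of varieties $P_\omega$.

Let $\alpha_n$ be the class $(1,0)$. Over $k$ it is the reduction of the virtual point $\alpha$ defined by $t$. The same description holds for $\Pi_a$, with $\Theta\otimes O'$ in place of $\Theta$. By Lemma 6(3), our point of $\mathcal W(\Theta)$ gives $b_1,\dots,b_d\in\Pi_a(O)$ with
$$\sum[b_i]=d\,\alpha_n\quad\text{in }H^0(O,h_n(\Pi_a))\text{ for all }n.\tag{1}$$

Over $s\ne0$, the families $\mathcal R$ and $\mathcal M$ are constant in $s$. Let $\bar R$ be a nice compactification over $k$ of the fibre of $\mathcal R$ at $s=1$. Let $M$ be a nice equivariant compactification of the generic fibre of $\mathcal M|_{s=1}$, over $F=k(\mathcal H)$. These fibres are geometrically connected, since they are connected and the relevant components contain geometrically connected subvarieties.

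The rational map $\mathcal R_k\dashrightarrow\bar R$ sends $\alpha$ to a virtual point $\bar\alpha$. Choose a nice blowup $\Phi$ of $\bar R_F$ that maps to $M^G$.

Let $k^\sharp$ be the function field of the analogue of $\Pi_k$ formed with $P'$. It is regular over $k$. Over $k^\sharp$ there are $d$ points of $\Pi$ whose classes sum to $d\alpha$. By Lang–Nishimura they give points of $\Phi$ with the same torsor values. So Lemma 5 applies with $F_2=k^\sharp(\mathcal H)$. Fix the integer $n$ that it provides.

**Step 4: smoothing.** We use Gabber's theorem [Ga]: torsion étale cohomology of a henselian pair equals that of its closed subscheme. Thus $\alpha_n$ extends to a class $\tilde\alpha$ in $h_n(\mathcal R)$ over the henselization of $\mathbb A^1_O$ along $s=0$.

We claim that $\tilde\alpha$ maps to $\bar\alpha\bmod\ell^n$ at the generic point. On $s\ne0$, relative purity gives $\tilde\alpha=\alpha'+(s)\cup\beta$ with $\alpha',\beta$ defined over $O$. The torsor $t_{\bar\alpha}$ extends over $\mathcal R_k$. Its value on $\tilde\alpha$ vanishes at $s=0$, hence over $k[[s]]$. Comparing over $k((s))$ shows that $\alpha'$ maps to $\bar\alpha$ and $\beta$ maps to zero. This proves the claim.

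Consider the section $b=(b_1,\dots,b_d)$ of the fibre power $\mathcal M^d_{\mathcal B}$. By (1) and Gabber's theorem, it has a connected affine étale neighbourhood $\mathcal T$ on which the tautological maps $f_i$ satisfy $\sum[f_i]=d\tilde\alpha$. Refine $\mathcal T$ so that the claim holds over its function field. Lemma 5, with $F_1=k(\mathcal T)$, now gives $N$.

**Step 5: a locally soluble member.** Pull $\mathcal T$ back along the section $s\mapsto a+s(s\psi)^{\ell-1}$ of $\mathcal B$, and apply Lemma 4(ii). We obtain a point of degree prime to $\ell$ at which $s$ is a $T$-unit. The corresponding curve is birational to
$$y^\ell=a+s^\ell\psi^{\ell-1}.$$
Excluding finitely many values of $s$, its polynomial $g$ is separable of degree $r$.

Above $v\in T$, this curve has a local point over $\infty$ or over $\Theta$, by Step 1. At any other prime, the reduction of the right side has a pole of order $\ell-1$ at a simple root of $p$. The reduced equation is therefore geometrically integral. Lang–Weil and Hensel's lemma give local $\ell$-solubility. This proves (d). ∎

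## 5. Two curves with large Galois action

A *$G$-curve* will mean a nice curve $\Gamma$ with a faithful $G$-action and nonempty fixed scheme $R$, such that $G$ acts by one character on all tangent lines at $R$. We also choose a rational point $o$ of $\Gamma_0=\Gamma/G$ outside $R$. The degree of $R$ is divisible by $\ell$. Put
$$A=\ker(\operatorname{Nm}:\operatorname{Jac}\Gamma\to\operatorname{Jac}\Gamma_0),\qquad Y=\operatorname{Nm}^{-1}(o)\subset\operatorname{Pic}^1_\Gamma,\qquad H=(\operatorname{Jac}\Gamma_0)[\ell].$$
Then $A$ is an abelian variety and $Y$ is a torsor under it.

Let $\hat W$ be the group of $G$-fixed geometric divisor classes whose norm is a multiple of $o$, modulo the pullback of $o$. Fixed classes are represented by pullbacks and ramification points, so there is an exact sequence
$$0\to H\to\hat W\to\mathbb F_\ell^R/\langle\mathbf 1\rangle\to0.$$
The elements of degree $0$ modulo $\ell$ form $W=A^G$. Those of degree $1$ form $Y^G$. The quotient $Q=W/H$ is the module of vectors with sum zero, modulo constants. Over $\mathbb C$, the group $\hat W$ is $H_1(\Gamma_0,R\cup o;\mathbb F_\ell)$ modulo the class of the cover.

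Let $\mathcal G(\Gamma)$ be the group of automorphisms of $\hat W$ that preserve $H$, permute $R$ on the quotient, and act on $H$ through $\operatorname{Sp}(H)$. If $\ell=2$, we fix a rational theta characteristic on $\Gamma_0$ and use its orthogonal group instead of $\operatorname{Sp}(H)$.

We use two kinds of bad reduction. In both, $o$ remains a smooth point outside $R$.

- At a *collision*, $\Gamma_0$ has good reduction and the discriminant of $R$ has valuation $1$.
- At a *node*, $\Gamma_0$ has a regular model whose fibre is geometrically irreducible with one node, and $R$ stays étale and away from that node.

**Proposition 9.** *There is a suitable extension $K/k$ of degree prime to $\ell$, with $G$-curves $C,\Gamma$ over $K$ and $C/G=\mathbb P^1$, such that:*

1. *If $C^\tau$ and $\Gamma^\tau$ are $\ell$-soluble for some $\tau$, then so is $X_K$.*
2. *$C$ is everywhere locally $\ell$-soluble, and $\Gamma$ has a rational point above $o$.*
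3. *Both fixed schemes have even degree at least $10\ell$, and $\dim H_\Gamma\ge10$. The Galois group of $L=K(\mu_\ell)$ acts through all of $\mathcal G(C)\times\mathcal G(\Gamma)$.*
4. *There are distinct primes $w_1,w_2,w_3\nmid2\ell$ as follows. At $w_1$, the curve $C$ has a collision, and $R_\Gamma$ and $Y_\Gamma^G$ have local points. The curve $\Gamma$ has a collision at $w_2$ and a node at $w_3$, and $C$ has good reduction at both.*
5. *If $\ell$ is odd, $w_1$ and $w_2$ are inert in $L$. Their decomposition groups act through $2$-groups on $\hat W_C$, and that of $w_2$ does so on $\hat W_\Gamma$.*

*Proof.* **A fixed divisor.** Take $N$ from Proposition 8. Let $Z$ be the component of $N^G$ containing the point in (b). It is geometrically irreducible.

Replace $N$ by $N\times\mathbb P(V)$, where $V$ is three copies of the regular representation, and replace $Z$ by $Z\times\mathbb P(V^G)$. The normal bundle of each fixed component now contains each weight $1,\dots,\ell-1$ at least three times.

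Blow up $Z$, replace $Z$ by the projectivized weight-one part of its normal bundle, and repeat. After $\ell-1$ steps, $Z$ is a divisor and every other fixed component has codimension at least $3$. Proposition 8 remains true, with the point of (b) lying on $Z$.

**The family.** A general complete intersection surface $\Sigma_0\subset N/G$ is smooth. Its preimage is a $G$-cover branched along a smooth geometrically irreducible curve. By Lefschetz and total ramification, $H_1(\Sigma_0,\mathbb Z/\ell)=0$ geometrically.

Fix an ample class $\mathcal A$ and a large integer $m$. Take $\Gamma_0\in|2m\mathcal A|$ if $\ell$ is odd. Take $\Gamma_0\in|K_{\Sigma_0}+2m\mathcal A|$ if $\ell=2$, so that adjunction supplies a theta characteristic. Let $\Gamma$ be the preimage of $\Gamma_0$, choose $x\in\Gamma$, and let $o$ be its image. For $C$ take $o=\infty$.

Let $\mathcal V$ be a nice model over $k$ of the product of $\mathbb P^1$ with the space of data $(g,\Sigma_0,\Gamma_0,x)$. We arrange that $g$ extends to a morphism to the projective closure of $\mathcal H$. The extra factor $\mathbb P^1$ lets us prescribe the residue fields of closed points.

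The generic fibre over $\mathcal H$ is birational to the product of $N$ with a projective space. By Proposition 8(d) and Lang–Nishimura, $\mathcal V$ has a closed point $b$ of degree prime to $\ell$ at which $C$ is smooth and everywhere locally $\ell$-soluble. Property (1) holds on a dense open subset, by Proposition 8(c) and the $G$-invariance of evaluation.

**Monodromy.** The geometric monodromy surjects onto $\mathcal G(C)$, because the generic fibre over $\mathcal H$ is geometrically irreducible. Now fix $g$ and $\Sigma_0$.

Tangencies with the branch curve generate the symmetric group of $R$ and act trivially on $H$. Nodal degenerations fix $R$. Their vanishing cycles are conjugate, span $H$, and include an $E_6$ configuration since $m$ is large. By Janssen's theorems [Ja], the resulting transvections generate $\operatorname{Sp}(H)$ for odd $\ell$, and the orthogonal group for $\ell=2$.

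It remains to obtain the kernel $\operatorname{Hom}(\mathbb F_\ell^R/\langle\mathbf1\rangle,H)$. Consider a curve with a node on the branch curve. Locally its deformations are $uv=\epsilon$, with marked points given by $u+v=\epsilon'$.

The local monodromy contains a Dehn twist about a curve $\delta$ separating the two marked points, and a half twist exchanging them. Their commutator is
$$w\longmapsto w\pm(n_1-n_2)\delta,$$
where $(n_i)$ is the image of $w$ in $\mathbb F_\ell^R/\langle\mathbf1\rangle$.

A normal subgroup contained in the kernel has the form $I\otimes H$, where $I$ is a permutation-stable subspace of the vectors with sum zero. Here $I$ contains $e_1-e_2$, so it is the whole space. The monodromy is therefore $\mathcal G(C)\times\mathcal G(\Gamma)$.

**Three degenerations.** Specializing Proposition 8(b) gives a point of $Z$ over $k_1(\mathcal H)$, for a number field $k_1/k$ linearly disjoint from $k(\mu_\ell)$. Embed $k_1(\mathcal H)$ in $k_1((s))$ by a generic arc transverse to the discriminant.

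Points over $k_1((s))$ are Zariski dense in $Z$. Choose a general $\Gamma$ through one of them, and choose $x$ close to it. Then $o$ differs from this branch point by an element of $\ell\operatorname{Jac}\Gamma_0$. So both $R_\Gamma$ and $Y_\Gamma^G$ have points over $k_1((s))$. This defines a smooth arc in $\mathcal V$, with centre $\beta_1$.

Choose general closed points $\beta_2,\beta_3$ on the tangency and nodal divisors. These divisors are geometrically irreducible, so the residue fields may be taken linearly disjoint from $k(\mu_\ell)$.

By Bertini there is a nice curve $S\subset\mathcal V$ with the same monodromy that contains $b$, approximates the arc to high order, and crosses the two divisors transversally at $\beta_2,\beta_3$.

**Specialization.** Choose a function $\varphi$ on $S$ with polar divisor $jb$, where $j$ is large and prime to $\ell$. Require it to vanish wherever $g$ has a pole or $C$ is not geometrically integral, and to be nonzero and étale at each $\beta_i$. Spread everything out away from a finite set $T$ of places.

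By Chebotarev, choose large primes of degree one of the fields $k(\beta_i)$, lying over distinct primes of $k$. For odd $\ell$, choose their Frobenius elements in the residual Galois groups to have $2$-power order and to act nontrivially on $\mu_\ell$.

Hilbert irreducibility with strong approximation [Ek] gives $c\in O_k$ such that:

- the fibre $\varphi=1/c$ is one closed point $\operatorname{Spec}K$ with full Galois group, including the action on $\mu_\ell$;
- $c$ is small at the finite places of $T$, and at the real places if $\ell=2$;
- $1/c-\varphi(\beta_i)$ is a uniformizer at the chosen prime.

The degree of $K$ is prime to $\ell$. The last condition gives primes $w_i$ at which the point meets $\beta_i$ transversally. This proves (3)–(5).

At the places where $c$ is small, the point is close to $b$, so $C$ is $\ell$-soluble. Outside $T$ we have $|\varphi|\ge1$, so $C$ has geometrically integral reduction. The remaining archimedean places impose no condition. This proves (2). ∎

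## 6. Twisting

We find $\tau$ such that $C^\tau$ and $\Gamma^\tau$ both have divisors of degree $1$. By Proposition 9(1), this proves Proposition 7. We use local and global duality as in [Mi].

### 6.1 A criterion

The following notation applies to either curve, with $H=0$ for $C$. Let $\varepsilon$ be the character of $L/K$. Write $V^+=V$, and $V^-$ for the twist of $V$ by $\varepsilon$. If $\ell=2$, ignore the signs.

Choose a generator $\sigma$ of $G(L)$. Put $\pi=\sigma-\sigma^{-1}$ for odd $\ell$, and $\pi=2$ for $\ell=2$. This is a $K$-isogeny $A\to A^-$ with kernel $W$. It factors as
$$A\xrightarrow{\ \lambda\ }A^\vee\xrightarrow{\ \lambda'\ }A^-,$$
where $\lambda$ is the polarization induced by the Jacobian. The two kernels are $H$ and $Q$. The dual of $\lambda'$ is, up to sign, its twist by $\varepsilon$. The module $W'=A^\vee[\pi]$ is the linear dual of $W$.

Twisting by $\tau$ does not change these finite modules, or $Y^G$. Let $S(H^\pm)$ and $S(Q^\pm)$ be the Selmer groups of the twisted isogenies. The local conditions for each $H^\pm$ are self-dual. Those for $Q^+$ and $Q^-$ are dual to each other.

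Call $\tau$ *admissible* at a place if both twisted curves are locally $\ell$-soluble there and both torsors $Y^\tau$ have local points. By Proposition 9(2), $\tau=1$ is admissible everywhere.

**Lemma 10.** *Assume* (Ш). *Let $\tau$ be admissible everywhere. Suppose that, for one of the curves, $S(H^\pm)=0$, $\dim S(Q^+)\le1$, and $S(Q^-)=0$ if $\ell$ is odd. Then its twist has a divisor of degree $1$.*

*Proof.* We omit $\tau$ and take $\ell$-primary parts. The map $\lambda$ is injective on $\text{Ш}(A^\pm)$, hence bijective. So these groups carry nondegenerate antisymmetric Cassels–Tate pairings. The class $[Y]$ is killed by $\pi$.

Suppose $\ell$ is odd. Then both groups have square order. The map $\lambda':\text{Ш}(A^\vee)\to\text{Ш}(A^-)$ is surjective, because its dual is injective. Its kernel has square order at most $\ell$, so it is trivial. Hence $\pi$ is injective and $[Y]=0$.

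Suppose $\ell=2$. Then $\text{Ш}(A)$ is cyclic, and antisymmetry forces its order to be at most $2$. If $[Y]\ne0$, its self-pairing is nonzero. This pairing equals $\langle\operatorname{Pic}^1,\operatorname{Pic}^1\rangle$ on the Jacobian.

Put $c=[\operatorname{Pic}^{g-1}]$, where $g$ is the genus. By Poonen–Stoll [PS], $\langle x,x\rangle=\langle x,c\rangle$ for all $x$. They also show that $\langle c,c\rangle=0$ when the curve has local divisors of degree $1$ everywhere. Here $c$ is $0$ or $[\operatorname{Pic}^1]$, so the self-pairing vanishes. Thus again $[Y]=0$.

So $\operatorname{Pic}^1$ has a rational point. It is represented by a divisor, since the curve has local divisors of degree $1$ everywhere. ∎

### 6.2 Local conditions

Let $w\nmid2\ell$ be a prime at which the curve has good reduction, a collision, or a node. Write $I\subset D$ for the inertia and decomposition groups.

Before twisting, a generator of tame inertia acts on $T_\ell A$ as $1+\nu$. At good reduction, $\nu=0$. In the other two cases, $\nu$ has rank one over $\mathbb Z_\ell[\zeta_\ell]$, by counting vanishing cycles. It is nonzero modulo $\pi$, because inertia acts nontrivially on $Q$ or $H$. Thus $\operatorname{coker}\nu$ is torsion-free, and the component groups have order prime to $\ell$. With Lang's theorem, this gives:

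**(L1)** If $\tau$ is unramified at $w$, the admissibility conditions for this curve hold, and every local condition is the unramified subgroup.

Now let $\tau$ be ramified at $w$. Assume good reduction, or a collision with $\ell$ odd. In the second case, $\nu$ has an eigenvalue congruent to $-2$ modulo $\pi$, and its eigenline splits off.

In both cases, the inertia invariants of the $\ell$-primary torsion of $A^\tau$ and its dual are $W^I$ and $W'^I$. The local condition for $H$ is therefore $W'^D/\lambda W^D$. The class of $x\in W'^D$ is unramified exactly when $x\in\lambda W^I$. The other local conditions have the same description. We obtain:

**(L2)** If $D$ acts on $W$ through a group of order prime to $\ell$, every local condition is complementary to the unramified subgroup. The same holds if $\ell=2$ and one of $H^D,Q^D$ is zero.

**(L3)** At good reduction, the local condition for $H^\pm$ is unramified if and only if every $D$-invariant functional on $W^\pm$ vanishes on $H^\pm$.

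Finally, if $D$ fixes a point of $Y^G$ and has an orbit of size prime to $\ell$ on $R$, then every twist satisfies the admissibility conditions for that curve at $w$.

### 6.3 Choosing primes

Let $F$ be the field cut out by $\hat W_C$, $\hat W_\Gamma$ and $\mu_\ell$. From now on $H=H_\Gamma$. The modules $H^\pm,Q_C^\pm,Q_\Gamma^\pm$ are absolutely irreducible and pairwise nonisomorphic.

For each curve, $H^1(F/K,Q^+)$ is spanned by the class $\bar y$ of the vectors with sum $1$. For the other modules, $H^1(F/K,\cdot)=0$. These statements follow by inflation–restriction from three facts:

- $H^1(S_r,Q)=\mathbb F_\ell\bar y$, by Shapiro's lemma and homological stability;
- $H^1(\operatorname{Sp}(H),H)=0$ for odd $\ell$, and $H^1(\operatorname{O}(H),H)=0$ for $\ell=2$ [Po];
- the kernel $\operatorname{Hom}(\mathbb F_\ell^R/\langle\mathbf1\rangle,H)$ has no quotient $H$, because $\mathbb F_\ell^R/\langle\mathbf1\rangle$ has no invariants.

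Consequently, classes $x_i\in H^1(K,V_i)$ that are independent modulo the classes $\bar y$ define a surjection $\operatorname{Gal}_F\to\prod V_i$. By Chebotarev, there are primes $w$ with any Frobenius $\gamma\in\operatorname{Gal}(F/K)$ and any prescribed localizations $x_{i,w}\in V_i/(\gamma-1)$.

Let $T$ contain the archimedean places, the primes dividing $2\ell$, the bad primes, and the primes ramified in the current $\tau$. To *twist at* $w\notin T$ means to multiply $\tau$ by an element that is ramified only at $w$ and is an $\ell$-th power at all places of $T$. This is possible when $w$ is trivial in a suitable ray class group modulo $\ell$.

For odd $\ell$, the Galois groups above have no quotient $\mathbb Z/\ell$. So the ray class of $w$ can be prescribed freely.

For $\ell=2$, their characters are generated by the two permutation signs and the Dickson invariant of $H$. We allow unramified changes of $\tau$ at $w_2,w_3$, and at first also at $w_1$. No nontrivial character is unramified at all three primes. Only the sign for $C$ is unramified at both $w_2$ and $w_3$. Thus $\gamma$ is unrestricted while changes at $w_1$ are allowed. Afterwards, $\gamma$ need only be even on $R_C$.

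Global reciprocity gives the following rule.

**(R)** Suppose that the new local condition for $V$ meets the unramified subgroup trivially. Suppose also that the old Selmer group of the dual module surjects onto its unramified subgroup at $w$. Then the new $S(V)$ is the kernel of localization at $w$ on the old $S(V)$.

Indeed, reciprocity forces every class in the new group to be unramified at $w$, and hence trivial there.

Call $\gamma$ *silent* on $V$ if it has no eigenvalue $\pm1$ on $V$. Twisting then leaves $S(V^\pm)$ unchanged. Silent elements exist:

- On $Q$, use cycle type $(1,r-1)$, where $r=\deg R$.
- On $H$ with $\ell$ odd, use semisimple $2\times2$ blocks of determinant $-1$ and nonzero trace.
- On $H$ with $\ell=2$, use elements of order $3$ on anisotropic planes, and if necessary one block of dimension $4$ and order $5$.

Unless stated otherwise, each $\gamma$ below is silent on all modules not mentioned, and block diagonal for a splitting of $\hat W$. For odd $\ell$ it has $\varepsilon(\gamma)=-1$. Every permutation we use has a cycle of length prime to $\ell$, so admissibility is preserved.

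### 6.4 The case $\ell=2$

Suppose $S(Q_C)$ contains a class $x\notin\langle\bar y\rangle$. Choose $\gamma$ of cycle type $(1,2,r-3)$ on $R_C$. Then $\dim Q_C^\gamma=1$, and we can arrange $x_w\ne0$. By (L1), (L2) and (R), twisting lowers $\dim S(Q_C)$.

A change at $w_1$ may alter the Selmer groups of $\Gamma$, but it preserves admissibility by Proposition 9(4). Repeat until $\dim S(Q_C)\le1$. Then keep $\tau$ fixed at $w_1$.

Reduce $S(Q_\Gamma)$ in the same way. The silent permutation on $R_C$ is even, as required.

Finally, suppose $0\ne x\in S(H)$. Let $\gamma$ be a transvection on one anisotropic plane and silent on its orthogonal complement. Then $\dim H^\gamma=1$. Choose $x_w\ne0$ and twist. This lowers $\dim S(H)$.

After finitely many steps, Lemma 10 applies to both curves.

### 6.5 The case of odd $\ell$

For each curve put $i=\dim S(Q^+)-\dim S(Q^-)$. At an inert prime satisfying (L2), the Greenberg–Wiles formula shows that twisting changes $i$ by
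$$\dim(Q^-)^D-\dim(Q^+)^D.$$
Modulo $2$, this is the number of inertia orbits on $R$. Since $\deg R$ is even, the change is even at good reduction and odd at a collision.

At such a prime, $\dim S(H^\pm)$ changes modulo $2$ by $\dim(H^\pm)^D$ [MR, Theorem 1.4]. These two dimensions are equal, because Frobenius has symplectic multiplier $-1$.

We can also make a ramified twist at $w_1$ or $w_2$, by pairing it with a silent prime in the inverse ray class.

**Step 1.** Twist at $w_1$, if necessary, to make $i_C$ odd.

**Step 2.** We arrange that $\dim S(H^+)\equiv\dim S(H^-)\pmod2$. Choose a semisimple $\gamma_0$ with each eigenvalue $\pm1$ occurring once on $H$, and with cycle type $(2,r-2)$ on $R_\Gamma$. Let $u:\hat W\to H$ send a $(-1)$-eigenline of the permutation block onto the $(-1)$-eigenline of $H$, and kill a $\gamma_0$-stable complement containing $H$.

Put $\gamma=\gamma_0(1+u)$. It fixes a point of $Y^G$. We have $H\subset(\gamma+1)W$ and $H\not\subset(\gamma-1)W$. By (L3), twisting leaves the local condition for $H^-$ unchanged. It replaces that for $H^+$ by the other isotropic line. So it changes only the parity of $\dim S(H^+)$ among these two dimensions. Use this twist if necessary.

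**Step 3.** Twist at $w_2$, if necessary, to make $i_\Gamma$ odd. The parities arranged in Steps 1 and 2 are preserved.

**Step 4.** Choose a semisimple $\gamma$ with each eigenvalue $\pm1$ occurring once on $H$. Arrange that localization is nonzero on each nonzero group $S(H^\pm)$. By (R), each nonzero group loses one dimension. A zero group acquires dimension $1$. Since the two dimensions have the same parity, repetition ends with $S(H^+)=S(H^-)=0$.

**Step 5.** Treat each curve in turn. Cycle type $(2,r-2)$ has no eigenvalue $1$ on $Q$, and has eigenvalue $-1$ twice. If $0\ne x\in S(Q^-)$, choose $x_w\ne0$. By (R), twisting lowers $\dim S(Q^-)$. Repeat until $S(Q^-)=0$.

The index $i$ is still odd, so $\dim S(Q^+)$ is odd. If it is at least $3$, choose two classes independent modulo $\bar y$. Use cycle type
$$(1,\ 1,\ 2\ell-1,\ r-2\ell-1),$$
which has eigenvalue $1$ twice on $Q$ and no eigenvalue $-1$. Arrange that the two classes span the unramified subgroup. By (R), twisting lowers $\dim S(Q^+)$ by $2$ and keeps $S(Q^-)=0$. Repeat until $\dim S(Q^+)=1$.

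Lemma 10 now applies to both curves. This proves Proposition 7, and with it Theorem 1. ∎
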